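# Fractal Eigenfunctions and a Dimension Drop for Ergodic Jacobi Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a fractal spectral measure forces fractal eigenfunctions in every ergodic family of Jacobi matrices. Consider the energies near which the spectral measure resembles neither Lebesgue measure nor a point mass on a positive proportion of scales. At almost every such energy, the subordinate solution has squared norm at most $L^{1-c}$ on $[-L,L]$ for infinitely many $L$, and the spectral measure exceeds the density of states by a power of the scale along a sequence of scales. The constant $c$ depends only on the degree of fractality. In particular, for the Fibonacci Hamiltonian at every coupling and almost every phase, the spectral measure has strictly smaller Hausdorff dimension than the density of states.

## 1. Introduction

The subordinacy theory of Gilbert and Pearson [GP87] identifies the generalized eigenfunctions that carry the singular spectrum of a one-dimensional operator. On the whole line they are the solutions that are subordinate at both ends. We refer to Gilbert [G89], to Khan–Pearson [KP92] and [T00] for Jacobi matrices, and to Guo–Damanik–Ong [GDO22] for extended CMV matrices. The theory compares these solutions with the other solutions at the same energy. It leaves open how large they are.

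The squared norm of an eigenfunction on $[-L,L]$ is bounded for a bound state and grows like $L$ for a Bloch wave. For spectrally almost every energy it is $O(L^{1+\varepsilon})$ for every $\varepsilon>0$ [LS99]. In ergodic models with a fractal spectrum, such as quasicrystals, the eigenfunctions are expected to be *critical*, with mass growing like a power of $L$ strictly less than one. This picture goes back at least to Kohmoto–Sutherland–Tang [KST87], where it rests on numerics and on calculations at special energies. Power-law subordinacy [JL99, JL00, DKL00] relates the dimension of the spectral measure to a *ratio* of two growth exponents, and so does not decide the question.

A related problem is to compare the spectral measure of one operator of the family with its average, the density of states. Deift and Simon [DS83] showed that the singular spectral measures of two independent members of the family are mutually singular where the Lyapunov exponent is positive; Marx [M11] extended this to Jacobi matrices. The case of zero exponent, which includes the Fibonacci Hamiltonian, is posed as an open problem in [S20]. For that model, Damanik–Gorodetski–Yessen [DGY16] proved that the density of states has strictly smaller dimension than the spectrum. It is natural to ask whether the dimension drops again when one passes to an individual spectral measure.

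This paper answers both questions, with a gain of a power, wherever the spectral measure is fractal. Nothing is assumed about the base dynamics or the Lyapunov exponent. We are not aware of an earlier general result of this kind. The main new ingredient is a deterministic rigidity statement: neighboring sites of a Jacobi matrix cannot all have the same rescaled local spectral measure, unless that measure has no singular continuous part.

The remaining tools have known ancestors. Accumulating a discrepancy between two measures over many scales is the method behind the dimension drop for harmonic measure [C85, B87], and we implement it with Hellinger integrals as in [K48]. The scale-invariant laws of Section 5.1 are a version of the tangent measure distributions of [MP98, H10]. Rescaling limits of Weyl functions and transfer matrices were used for a different purpose in [ELS21].

Section 2 contains the statements. Section 3 collects preliminary facts, and Section 4 proves the rigidity statement. The main theorem is proved in Section 5 and its corollaries in Section 6.

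## 2. Setting and Main Result

Let $T$ be an invertible ergodic transformation of a probability space $(\Omega,\mathbf P)$. Let $a:\Omega\to(0,\infty)$ and $b:\Omega\to\mathbb R$ be bounded and measurable. With $a_n=a(T^n\omega)$ and $b_n=b(T^n\omega)$, define $H_\omega$ on $\ell^2(\mathbb Z)$ by
$$
(H_\omega u)(n)=a_{n-1}u(n-1)+b_nu(n)+a_nu(n+1).
$$
The case $a\equiv1$ is that of ergodic Schrödinger operators.

Let $\mu_{\omega,n}$ be the spectral measure of $\delta_n$. The *canonical spectral measure* and the *density of states* are
$$
\Lambda_\omega=\mu_{\omega,0}+\mu_{\omega,1},\qquad N=\int\mu_{\omega,0}\,d\mathbf P(\omega).
$$
Every spectral measure of $H_\omega$ is absolutely continuous with respect to $\Lambda_\omega$. The almost sure spectrum is $\Sigma=\operatorname{supp}N$.

For almost every $E$ with respect to the singular part of $\Lambda_\omega$, the equation $H_\omega u=Eu$ has a real solution $u_E$ that is subordinate at both ends. We normalize it by $u_E(0)^2+u_E(1)^2=1$.

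We next say what it means for a measure to be fractal at a point. A *Herglotz function* is a holomorphic self-map of the upper half-plane $\mathbb C_+$. The basic example is $F_\mu(z)=\int(x-z)^{-1}d\mu(x)$, for a finite nonzero measure $\mu$. Let $\mathcal H$ be the compact space of Herglotz functions with $g(i)=i$, with locally uniform convergence. The *blow-up* of a Herglotz function $F$ at $z=x+iy$ is
$$
F^z(w)=\frac{F(x+yw)-\operatorname{Re}F(z)}{\operatorname{Im}F(z)},\qquad F^z\in\mathcal H .
$$
Thus $F_\mu^{E+iy}$ records the shape of $\mu$ at distance about $y$ from $E$. Lebesgue measure and a point mass at $E$ give the two *trivial* shapes,
$$
\mathcal T=\{\,w\mapsto i,\quad w\mapsto-1/w\,\}.
$$

Let $p_y(x)=y/(\pi(x^2+y^2))$. We metrize $\mathcal H$ by
$$
d(g,f)^2=\frac12\int_{-1}^1\bigl(\sqrt{q_g}-\sqrt{q_f}\bigr)^2d\xi,\qquad q_g(\xi)=p_{1/2}(\xi)\operatorname{Im}g(\xi+i/2). \tag{2.1}
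$$

**Definition 2.1.** The *fractality* of $\mu$ at $E$ is
$$
\varphi(\mu,E)=\liminf_{k\to\infty}\frac1k\sum_{j=0}^{k-1}d\bigl(F_\mu^{E+i2^{-j}},\mathcal T\bigr).
$$

Whether $\varphi$ is positive does not depend on the choice of metric. Write $B(E,r)=(E-r,E+r)$. Then $\varphi(\mu,E)>0$ if, for example, the ratios $\mu(B(E,2^{-j}))/\mu(B(E,2^{-j-1}))$ stay a fixed distance away from $1$ and $2$ on a set of $j$ of positive lower density.

Our main result is the following.

**Theorem 2.2.** *For every $\varepsilon>0$ there is $c=c(\varepsilon)>0$ such that the following holds for every ergodic family of Jacobi matrices, for $\mathbf P$-almost every $\omega$, and for $\Lambda_\omega$-almost every $E$.*

*(a) If $\varphi(\Lambda_\omega,E)\ge\varepsilon$, then*
$$
\liminf_{L\to\infty}\frac{\log\sum_{|n|\le L}u_E(n)^2}{\log L}<1-c. \tag{2.2}
$$

*(b) If $\varphi(\Lambda_\omega,E)\ge\varepsilon$ or $\varphi(N,E)\ge\varepsilon$, then*
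$$
\limsup_{r\downarrow0}\frac1{\log(1/r)}\log\frac{\Lambda_\omega(B(E,r))}{N(B(E,r))}>c. \tag{2.3}
$$

**Remark 2.3.** Some hypothesis is needed, since both conclusions fail for the free Laplacian. The constant $c$ comes from compactness and is not explicit, and the conclusions hold along sequences of scales. For an extended CMV matrix $\mathcal E=\mathcal L\mathcal M$ with real Verblunsky coefficients, $2+\mathcal E+\mathcal E^*$ is the square of the Jacobi matrix $\mathcal L+\mathcal M$, to which the theorem applies. We do not treat complex Verblunsky coefficients.

The hypothesis can often be read off from the geometry of the spectrum. We call $\Sigma$ *porous* if there is $\beta>0$ such that each interval $I$ with $|I|\le1$ contains an open interval of length $\beta|I|$ disjoint from $\Sigma$.

The lower and upper local dimensions of $\mu$ at $E$ are the lower and upper limits of $\log\mu(B(E,r))/\log r$ as $r\downarrow0$. Their $\mu$-essential suprema are denoted by $\dim_H\mu$ and $\dim_P\mu$. These are the least Hausdorff and packing dimensions of a set carrying $\mu$; see [F97, Chapter 10].

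**Corollary 2.4.** *Suppose that $\Sigma$ is porous.*

*(a) For each $\alpha\in(0,1]$ there is $c>0$ such that, almost surely, (2.2) and (2.3) hold at $\Lambda_\omega$-almost every $E$ where $\Lambda_\omega$ has lower local dimension at least $\alpha$.*

*(b) If $\dim_PN>0$, then there is $\delta>0$ such that $\dim_H\Lambda_\omega\le\dim_PN-\delta$ almost surely.*

The Fibonacci Hamiltonian has $a\equiv1$ and $b_n=\lambda\chi_{[1-\vartheta,1)}(\omega+n\vartheta \bmod 1)$, where $\vartheta=(\sqrt5-1)/2$.

**Corollary 2.5.** *For the Fibonacci Hamiltonian with any $\lambda>0$, there is $c>0$ such that for almost every $\omega$,*
$$
\dim_H\Lambda_\omega\le\dim_HN-c,
$$
*and (2.2) holds for $\Lambda_\omega$-almost every $E$.*

We also obtain a power-law form of mutual singularity.

**Corollary 2.6.** *For $\mathbf P\times\mathbf P$-almost every $(\omega,\omega')$, Theorem 2.2(b) remains true with $N(B(E,r))$ replaced by $\Lambda_{\omega'}(B(E,r))$ in (2.3).*

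## 3. Preliminaries

### 3.1. Blow-ups

The formula
$$
g(w)=\int\frac{1+tw}{t-w}\,d\sigma_g(t)
$$
is a homeomorphism between $\mathcal H$ and the probability measures on $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$. For $g=F_\mu^{x+iy}$, the measure $\sigma_g$ is the normalized image of $p_y(E-x)\,d\mu(E)$ under $t=(E-x)/y$.

The map $(g,z)\mapsto g^z$ is continuous, and $(F^{x+iy})^w=F^{x+yw}$. If $t\in\mathbb R$ is an atom of $\sigma_g$, then $g^{t+iy}\to-1/w$ as $y\downarrow0$. If $g$ has a nontangential limit in $\mathbb C_+$ at $t$, then $g^{t+iy}\to i$. By Fatou's theorem,
$$
\lim_{y\downarrow0}g^{t+iy}\in\mathcal T\quad\text{for }(\sigma_{g,\mathrm{pp}}+\sigma_{g,\mathrm{ac}})\text{-almost every real }t. \tag{3.1}
$$
In particular, $\varphi(\mu,\cdot)$ vanishes almost everywhere with respect to $\mu_{\mathrm{pp}}+\mu_{\mathrm{ac}}$.

We check that (2.1) is a metric for the topology of $\mathcal H$. The function $d$ is continuous, and $d\le1$ because $\int q_g\le\operatorname{Im}g(i)=1$. If $d(g,f)=0$, then $\operatorname{Im}g=\operatorname{Im}f$ on the line $\operatorname{Im}w=1/2$, by real analyticity. The Poisson representation above this line shows that $\operatorname{Im}(g-f)$ is a multiple of $\operatorname{Im}w-1/2$. Evaluating at $i$ gives $g=f$.

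**Lemma 3.1.** *Let $\mu\ll\Lambda$ be finite measures. For $\mu$-almost every $E$, the ratio $\mu(B(E,r))/\Lambda(B(E,r))$ has a finite positive limit as $r\downarrow0$, and $d(F_\mu^{E+iy},F_\Lambda^{E+iy})\to0$ as $y\downarrow0$.*

*Proof.* Let $f=d\mu/d\Lambda$. By the differentiation theorem, at $\mu$-almost every $E$ we have $0<f(E)<\infty$,
$$
\int_{B(E,r)}|f-f(E)|\,d\Lambda=o(\Lambda(B(E,r))),\qquad \liminf_{r\downarrow0}\frac{\Lambda(B(E,r))}{r}>0.
$$
This gives the first claim. It also gives
$$
\int p_y(x-E)|f(x)-f(E)|\,d\Lambda(x)=o\Bigl(\int p_y(x-E)\,d\Lambda(x)\Bigr).
$$
So the total variation distance between the measures representing the two blow-ups tends to zero. ∎

### 3.2. Subordinate Solutions

For a bounded Jacobi matrix $J$ on $\ell^2(\mathbb Z)$, write
$$
G(n,l;z)=\langle\delta_n,(J-z)^{-1}\delta_l\rangle,\qquad G_n(z)=G(n,n;z).
$$
Take $J=H_\omega$ and put $w_n=d\mu_{\omega,n}/d\Lambda_\omega$. Then
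$$
w_n(E)=u_E(n)^2\quad\text{for almost every $E$ with respect to the singular part of }\Lambda_\omega. \tag{3.2}
$$
Indeed, Poltoratskii's theorem [P94] says that $F_{f\Lambda}(E+iy)/F_\Lambda(E+iy)\to f(E)$ for $f\in L^1(\Lambda)$ and $\Lambda_{\mathrm s}$-almost every $E$. Hence $G_n/(G_0+G_1)\to w_n(E)$. On the other hand, $G_n$ is the product of the two Weyl solutions at $n$, divided by their Wronskian. When $u_E$ exists, subordinacy theory [GP87, KP92] shows that both Weyl solutions, suitably normalized, converge to $u_E$ as $y\downarrow0$. So the same quotient tends to $u_E(n)^2$.

### 3.3. Polynomials with Real Zeros

Let $\mathfrak M$ be the field of functions on $\mathbb C_+$ that extend meromorphically to $\mathbb C$ and are real on $\mathbb R$. If $g\in\mathcal H\cap\mathfrak M$, then $\sigma_g$ is purely atomic.

For a nonzero real polynomial $R$ whose zeros $\lambda_j$ are all real, put
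$$
s(R)=\sum_j\frac1{1+\lambda_j^2}=-\operatorname{Im}\frac{R'(i)}{R(i)}.
$$

**Lemma 3.2.** *Let $R$ and $R_k$ be such polynomials.*

*(a) We have $|R(iy)|\ge y^{s(R)}|R(i)|$ for $y\ge1$.*

*(b) Suppose that $R_k\to R_\infty\not\equiv0$ locally uniformly on $\mathbb C_+$. Then the convergence extends to $\mathbb C$, the limit has no zeros in $\mathbb C_+$, and $s(R_k)\to-\operatorname{Im}(R_\infty'(i)/R_\infty(i))$.*

*(c) Suppose that $s(R_k)$ is bounded, and let $f_k$ be real rational Herglotz functions whose finite poles are zeros of $R_k$. Then a subsequence of $f_k$ converges on $\mathbb C_+$ either to $\infty$ or to an element of $\mathfrak M$.*

*Proof.* (a) With $v_j=(1+\lambda_j^2)^{-1}$, we have
$$
|R(iy)/R(i)|^2=\prod_j(1-v_j+v_jy^2)\ge\prod_j y^{2v_j}.
$$

(b) The limit has no zeros in $\mathbb C_+$ by Hurwitz's theorem. The inequality $|1+\zeta|\le\exp(\operatorname{Re}\zeta+|\zeta|^2/2)$ gives
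$$
|R_k(z)|\le|R_k(i)|\exp\Bigl(|z-i|\,\Bigl|\frac{R_k'(i)}{R_k(i)}\Bigr|+\tfrac12|z-i|^2s(R_k)\Bigr).
$$
Thus the $R_k$ are locally bounded on $\mathbb C$, and Vitali's theorem applies.

(c) If $f_k(i)$ is unbounded, a subsequence tends to $\infty$. Otherwise a subsequence converges together with its representing measures. These measures have a bounded number of atoms in each compact interval and no other mass there. The same is then true of the limit. ∎

Define the *mass* of a finite set $I\subset\mathbb Z$ by
$$
\mathfrak m(I)=\sum_{n\in I}\operatorname{Im}G_n(i).
$$
Each site has mass between $(1+\|J\|^2)^{-1}$ and $1$. Let $J_I$ be the restriction of $J$ to an interval $I$.

**Lemma 3.3.** *Let $J'$ be obtained from $J_I$ by arbitrary real changes of the diagonal entries at the endpoints of $I$. Then*
$$
|s(\det(z-J'))-\mathfrak m(I)|\le4.
$$
*If one endpoint is deleted instead, the bound holds with $5$ in place of $4$.*

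*Proof.* By the Schur complement formula, the compression of $(J-i)^{-1}$ to $I$ is the inverse of a matrix that differs from $J'-i$ in at most two diagonal entries. Its difference with $(J'-i)^{-1}$ therefore has rank at most two and norm at most two. Taking imaginary parts of traces gives the first claim. The second follows because one site has mass at most one. ∎

## 4. A Rigidity Property of Diagonal Green Functions

For a bounded Jacobi matrix $J$, put $g_n=(G_n)^i\in\mathcal H$ and
$$
K(n)=\frac{|G(n,0;i)|^2}{\operatorname{Im}G_0(i)},\qquad \operatorname{osc}(J)=\sum_nK(n)\,d(g_n,g_0)^2 .
$$
By the resolvent identity, $K$ is a probability distribution on $\mathbb Z$. The quantity $\operatorname{osc}(J)$ measures how much the shape of the local spectral measure varies among the sites coupled to the origin.

**Proposition 4.1.** *Let $J_k$ be bounded Jacobi matrices, with no uniform bound on their entries. If $g_0(J_k)\to g$ and $\operatorname{osc}(J_k)\to0$, then $\sigma_g$ has no singular continuous part.*

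*Proof.* Suppose that $\sigma_g$ has a singular continuous part. Then $g\notin\mathfrak M$. We suppress the index $k$ and pass to subsequences freely. Limits of functions are locally uniform.

**Step 1. Choice of a half-line.** Let $J_+$ be the restriction of $J$ to $n\ge1$, and let $m_+=a_0^2\langle\delta_1,(J_+-z)^{-1}\delta_1\rangle$. Define $m_-$ in the same way on the left. Then
$$
h:=-1/G_0=z-b_0+m_++m_-.
$$
So $h^i$ is a convex combination of $z$, $(m_+)^i$ and $(m_-)^i$. The last two have weights $\lambda_\pm=\operatorname{Im}m_\pm(i)/\operatorname{Im}h(i)$.

The function $g_0$ is the image of $h^i$ under a real Möbius map fixing $i$, and these maps form a compact group. Hence $\lim h^i\notin\mathfrak M$. After a reflection of $\mathbb Z$ if necessary, we may assume that
$$
\lim\lambda_+>0,\qquad m:=(m_+)^i\to\hat m\notin\mathfrak M. \tag{4.1}
$$

Write $m_+(i)=r+i\eta$. Let $C$ and $S$ solve $Ju=zu$ with $C_0=1$, $C_1=0$, $S_0=0$ and $a_0S_1=1$. Set
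$$
P=\sqrt\eta\,S,\qquad Q=\frac{rS-C}{\sqrt\eta},\qquad \psi=Q+mP,\qquad \Gamma=\eta G_0.
$$
The $P_n$ and $Q_n$ are real polynomials in $z$. On $n\ge1$ we have $\psi=a_0\eta^{-1/2}(J_+-z)^{-1}\delta_1$. The standard formulas for Green functions give
$$
\sum_{n\ge1}|\psi_n(z)|^2=\frac{\operatorname{Im}m(z)}{\operatorname{Im}z},\qquad
\langle\delta_n,(J_+-z)^{-1}\delta_n\rangle=P_n\psi_n,\qquad
G_n=(P_n+\Gamma\psi_n)\psi_n. \tag{4.2}
$$

The function $\Gamma$ is Herglotz and $|\Gamma(i)|\le1$, so we may assume that it has a finite limit $\hat\Gamma$. Moreover, $K(n)=\lambda_+|\psi_n(i)|^2$ for $n\ge1$. Therefore
$$
\sum_{n\ge1}|\psi_n(i)|^2=1,\qquad \sum_{n\ge1}|\psi_n(i)|^2d(g_n,g)^2\to0. \tag{4.3}
$$

**Step 2. Choice of three sites.** In this step the solutions are evaluated at $z=i$. Let $\chi$ be the solution with $G(j,n)=\chi_j\psi_n$ for $j\le n$. Put
$$
M_n=\mathfrak m([1,n]),\qquad X_n=\sum_{j\le n}|\chi_j|^2,\qquad \tau_n=\sum_{j>n}|\psi_j|^2.
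$$
The resolvent identity gives $\operatorname{Im}G_n(i)=|\psi_n|^2X_n+|\chi_n|^2\tau_n$. Summing over $[1,n]$ yields $M_n\le2X_n$.

The block of $(J-i)^{-1}$ with indices $j\le n<l$ has rank one and norm at most one, so $X_n\tau_n\le1$. Consequently,
$$
\operatorname{Im}G_n(i)\ge\tfrac12M_n|\psi_n(i)|^2,\qquad \tau_n\le2/M_n. \tag{4.4}
$$

We claim that $\tau_n$ cannot tend to zero for a sequence $n=n(k)\ge2$ with $M_n$ bounded. Impose a real boundary condition at $(n,n+1)$, and let $m^*(z)$ be the value of $\zeta$ for which $Q+\zeta P$ satisfies it. As the boundary condition varies, $m^*(i)$ traces the Weyl circle
$$
\sum_{j=1}^n|Q_j+\zeta P_j|^2=\operatorname{Im}\zeta ,
$$
whose radius is $\varrho=(2\sum_{j=1}^n|P_j|^2)^{-1}$; see [T00, Chapter 2]. If $\zeta_0$ is its center, then
$$
\tau_n=\operatorname{Im}m(i)-\sum_{j=1}^n|\psi_j|^2=\frac{\varrho^2-|m(i)-\zeta_0|^2}{2\varrho}.
$$
So there is a boundary condition with $|m(i)-m^*(i)|\le2\tau_n$.

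The function $m-m^*$ has no zeros in $\mathbb C_+$, since a Weyl solution at a nonreal energy satisfies no real boundary condition. If $\tau_n\to0$, Hurwitz's theorem therefore gives $m^*\to\hat m$. Lemmas 3.2(c) and 3.3 then imply $\hat m\in\mathfrak M$, contrary to (4.1). This proves the claim.

Now fix $A\ge12$, and let $n'$ be the first site with $M_{n'}\ge A$. By the claim, we may assume that $\tau_{n'}\ge\tau>0$. Let $n''$ be the first site with $M_{n''}\ge4/\tau$. By (4.4), the interval $(n',n'']$ has $|\psi|^2$-weight at least $\tau/2$. By (4.3), it contains a site $n=n(k)$ with $g_n\to g$. For this site, $M_{n-1}\ge A$ and $M_n$ is bounded in $k$.

We apply this three times, increasing $A$ each time. The result is a choice of sites $0<n_1<n_2<n_3$ such that

- $g_{n_l}\to g$ for $l=1,2,3$;
- $M_{n_3}$ is bounded;
- each of the open intervals $(0,n_1)$, $(n_1,n_2)$, $(n_2,n_3)$ has mass at least $12$.

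**Step 3. Entire limits.** Let $n=n_l$. We have $\psi_n/P_n=m-(-Q_n/P_n)$, and $-Q_n/P_n$ is a rational Herglotz function with poles at the eigenvalues of $J_{(0,n)}$. By Lemmas 3.2(c) and 3.3, it tends to $\infty$ or to an element of $\mathfrak M$.

Since $\hat m\notin\mathfrak M$, there is $z_0\in\mathbb C_+$ such that $|P_n(z_0)|/|\psi_n(z_0)|$ stays bounded. The resolvent identity for $J_+$ and (4.2) give
$$
|\psi_n(z)-\psi_n(z_0)|\le|z-z_0|\Bigl(\frac{|P_n(z_0)\psi_n(z_0)|}{\operatorname{Im}z_0}\Bigr)^{1/2}\Bigl(\frac{\operatorname{Im}m(z)}{\operatorname{Im}z}\Bigr)^{1/2}.
$$
Thus $\psi_n/|\psi_n(z_0)|$ is locally bounded on $\mathbb C_+$. We may assume that it converges to a function $\hat\psi_l$, which has no zeros by Hurwitz's theorem.

The limit of $\psi_n/P_n$ is likewise either $\infty$ or free of zeros. Hence $P_n/|\psi_n(z_0)|$ and $Q_n/|\psi_n(z_0)|$ converge on $\mathbb C_+$, to functions $\hat P_l$ and $\hat Q_l$ with $\hat\psi_l=\hat Q_l+\hat m\hat P_l$.

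For real $t$, the polynomial $Q_n+tP_n$ is a multiple of a characteristic polynomial as in Lemma 3.3, with $I=(0,n)$. Its normalized limit is nonzero for all but at most one $t$. By Lemma 3.2(b), the convergence holds on all of $\mathbb C$. So $\hat P_l$ and $\hat Q_l$ are entire and real on $\mathbb R$.

Introduce the vectors
$$
\ell_l=(\hat Q_l,\hat P_l),\qquad v=(1,\hat m),\qquad v'=(\hat\Gamma,1+\hat\Gamma\hat m),
$$
and note that $\det(v,v')=1$. By (4.2), $G_n/|\psi_n(z_0)|^2$ tends to $(\ell_l\cdot v)(\ell_l\cdot v')$, where the dot product is bilinear. By (4.4), this limit has positive imaginary part at $i$. Since $g_n\to g$, there are constants $\kappa_l>0$ and $c_l\in\mathbb R$ with
$$
(\ell_l\cdot v)(\ell_l\cdot v')=\kappa_lg+c_l,\qquad l=1,2,3. \tag{4.5}
$$

**Step 4. The three sites remain distinct in the limit.** For $l<l'$, put $W_{ll'}=\det(\ell_l,\ell_{l'})$. We show that $W_{ll'}\not\equiv0$.

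Otherwise $\ell_{l'}=f\ell_l$ for some $f\in\mathfrak M$, and (4.5) gives
$$
(\kappa_{l'}-f^2\kappa_l)\,g=f^2c_l-c_{l'}.
$$
Since $g\notin\mathfrak M$, it follows that $f$ is a nonzero constant. Choose a real $t$ with $\hat Q_l+t\hat P_l\not\equiv0$. By Lemma 3.2(b),
$$
s(Q_{n_{l'}}+tP_{n_{l'}})-s(Q_{n_l}+tP_{n_l})\to0.
$$
But Lemma 3.3 shows that this difference is at least $12-10=2$, a contradiction.

As a function of $n'$, the expression $Q_nP_{n'}-Q_{n'}P_n$ is a solution that vanishes at $n$. Its value at $n+1$ does not depend on $z$. For $n'>n$ it is therefore a real multiple of $\det(z-J_{(n,n')})$. So $W_{ll'}$ has no zeros in $\mathbb C_+$, and Lemmas 3.2(a) and 3.3 give
$$
|W_{ll'}(iy)|\ge y^8\,|W_{ll'}(i)|>0,\qquad y\ge1. \tag{4.6}
$$

**Step 5. The contradiction.** Since $\sigma_g$ has a singular continuous part, there are uncountably many real $t$ with $|g(t+iy)|\to\infty$ as $y\downarrow0$. Fix one of them. By (4.5), $\|v\|\,\|v'\|\to\infty$ at $t+iy$. As $\det(v,v')=1$, along a sequence of $y$ we have
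$$
v/\|v\|\to e,\qquad v'/\|v'\|\to\zeta e,
$$
with $e$ a unit vector and $|\zeta|=1$.

Dividing (4.5) by $\|v\|\,\|v'\|$ shows that $(\ell_l(t)\cdot e)^2/\kappa_l$ does not depend on $l$. If this number is zero, all $W_{ll'}(t)$ vanish. If it is not zero, pair the identity
$$
W_{23}\ell_1-W_{13}\ell_2+W_{12}\ell_3=0
$$
with $e$. In both cases, for some choice of signs,
$$
\sqrt{\kappa_2}\,W_{13}(t)=\pm\sqrt{\kappa_1}\,W_{23}(t)\pm\sqrt{\kappa_3}\,W_{12}(t).
$$

One choice of signs occurs for uncountably many $t$. For that choice, the identity holds on $\mathbb C$. By (4.6),
$$
\frac{W_{13}}{W_{12}W_{23}}(iy)=O(y^{-8}),\qquad y\to\infty. \tag{4.7}
$$

By Cramer's rule, however, $W_{12}W_{23}/W_{13}$ is a limit of real multiples of the Herglotz functions $\langle\delta_{n_2},(J_{(n_1,n_3)}-z)^{-1}\delta_{n_2}\rangle$. Up to sign it is a Herglotz function or a real constant. It is therefore $O(y)$ at $iy$, which contradicts (4.7). ∎

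Define
$$
\Psi(g)=\min\Bigl\{1,\ \inf\bigl\{\liminf_k\operatorname{osc}(J_k):\ g_0(J_k)\to g\bigr\}\Bigr\}.
$$
Then $\Psi$ is lower semicontinuous on $\mathcal H$, and $\operatorname{osc}(J)\ge\Psi(g_0(J))$ for every $J$. By Proposition 4.1 and a diagonal argument,
$$
\Psi(g)>0\quad\text{whenever $\sigma_g$ has a singular continuous part.} \tag{4.8}
$$

## 5. Proof of Theorem 2.2

We compare $\mu_{\omega,0}$ with a reference measure that is the same at neighboring sites. Proposition 4.1 forces their blow-ups to differ at fractal scales. A martingale then turns these differences into a power.

### 5.1. Scale-Invariant Laws

Let $\mathcal P$ be the set of probability laws of pairs $(g,t)\in\mathcal H\times\mathbb R$ with the following properties:

1. The variable $t$ has the standard Cauchy distribution.
2. The conditional law of $t$ given $g$ is $\sigma_g$.
3. The law of $g^{t+i}$ is invariant under the map $f\mapsto f^{i/2}$.

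The second property says that $\Phi(g)\bigl(\phi(t)-\int\phi\,d\sigma_g\bigr)$ has mean zero for all $\Phi\in C(\mathcal H)$ and $\phi\in C(\hat{\mathbb R})$. Thus all three properties pass to weak limits. The first also gives tightness, so $\mathcal P$ is compact.

**Lemma 5.1.** *For each $\varepsilon>0$ there is $c_0(\varepsilon)>0$ such that every $\nu\in\mathcal P$ with $\int d(g^{t+i},\mathcal T)\,d\nu\ge\varepsilon$ satisfies $\int\Psi(g)\,d\nu\ge c_0(\varepsilon)$.*

*Proof.* By compactness and lower semicontinuity, it suffices to show that $\int\Psi\,d\nu=0$ forces $g^{t+i}\in\mathcal T$ almost surely.

In that case, (4.8) shows that $\sigma_g$ almost surely has no singular continuous part. By property 2 and (3.1), the orbit $(g^{t+i2^{-j}})_{j\ge0}$ almost surely converges to a point of $\mathcal T$. By property 3 and the Poincaré recurrence theorem, $g^{t+i}$ is almost surely a limit point of this orbit. ∎

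### 5.2. A Random Approach to the Energy

Write $\mu=\mu_{\omega,0}$, so that $G_0=F_\mu$. Choose $(\omega,E)$ with law $d\mathbf P(\omega)\,d\mu(E)$. Independently, choose standard Cauchy variables $C_1,C_2,\dots$, and set
$$
y_j=2^{-j},\qquad x_j=E-\sum_{l>j}2^{-l}C_l,\qquad z_j=x_j+iy_j,\qquad t_j=\frac{E-x_j}{y_j}.
$$
Each $t_j$ is standard Cauchy and independent of $(\omega,E)$, and $x_j\to E$ almost surely. We write $\mathbb Q$ and $\mathbb E$ for probability and expectation on this space.

Given $\omega$, the law of $(x_0,\dots,x_k,E)$ is
$$
\prod_{j<k}p_{y_{j+1}}(x_j-x_{j+1})\cdot p_{y_k}(x_k-E)\,dx_0\cdots dx_k\,d\mu(E).
$$
This has three consequences.

- The pair $(\omega,x_j)$ has law $\pi^{-1}\operatorname{Im}G_0(x+iy_j)\,dx\,d\mathbf P$.
- Given $(\omega,x_0,\dots,x_j)$, the variable $t_j$ has law $\sigma_g$, where $g=G_0^{z_j}$.
- Given the same data, $(x_{j+1}-x_j)/y_j$ has density $q_g$.

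For each $k$, we use one of two reference measures $\rho$. The first is $\rho=N$. The second is the block average
$$
\rho=\frac1L\sum_{n\in I}\mu_{\omega,n},\qquad L=4^k,\qquad I=\{-U,\dots,L-1-U\}. \tag{5.1}
$$
Here $U$ is uniform on $\{0,\dots,L-1\}$ and independent of everything else. In both cases, put
$$
D_j=d(G_0^{z_j},F_\rho^{z_j})^2,\qquad Z_j=\frac{\operatorname{Im}G_0(z_j)}{\operatorname{Im}F_\rho(z_j)}.
$$
In the case (5.1), also put $Z_\infty=\frac{d\mu}{d\rho}(E)$.

**Lemma 5.2.** *For $Z=Z_k$, and in the case (5.1) also for $Z=Z_\infty$,*
$$
\mathbb Q\Bigl(\sum_{j<k}D_j>\tfrac12\log Z+\sqrt k\Bigr)\le e^{-\sqrt k}.
$$

*Proof.* Condition on $\omega$ and $U$ throughout. With $g=G_0^{z_j}$ and $f=F_\rho^{z_j}$,
$$
\mathbb E\bigl[(Z_j/Z_{j+1})^{1/2}\,\big|\,x_0,\dots,x_j\bigr]=\int\sqrt{q_gq_f}\,d\xi\le1-D_j\le e^{-D_j}.
$$
The Cauchy–Schwarz inequality gives $\mathbb EZ_0^{-1/2}\le1$. In the case (5.1), we also have
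$$
\mathbb E[Z_k/Z_\infty\mid x_0,\dots,x_k]=\frac{\int_{\{d\mu/d\rho>0\}}p_{y_k}(x_k-E)\,d\rho(E)}{\int p_{y_k}(x_k-E)\,d\rho(E)}\le1,
$$
and Jensen's inequality gives the same bound for $(Z_k/Z_\infty)^{1/2}$. Hence, for both choices of $Z$,
$$
\mathbb E\Bigl[Z^{-1/2}\exp\sum_{j<k}D_j\Bigr]\le1 .
$$
Now apply Markov's inequality. ∎

### 5.3. Averaging over Neighboring Sites

Call a measurable set $\mathcal A\subset\Omega\times\mathbb R$ *invariant* if, almost surely, its sections $\mathcal A_\omega$ and $\mathcal A_{T\omega}$ agree up to a $\Lambda_\omega$-null set. The projections $\Pi_\omega=1_{\mathcal A_\omega}(H_\omega)$ are then covariant under the shift.

**Lemma 5.3.** *Let $\mathcal A$ be invariant with $\mathbb Q(\mathcal A)>0$. Suppose that*
$$
\liminf_{k\to\infty}\frac1k\sum_{j<k}\mathbb E\bigl[d(G_0^{E+iy_j},\mathcal T)\,\big|\,\mathcal A\bigr]\ge\varepsilon. \tag{5.2}
$$
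*Then, for either choice of the reference measure,*
$$
\liminf_{k\to\infty}\frac1k\sum_{j<k}\mathbb E[D_j\mid\mathcal A]\ge\frac{c_0(\varepsilon)}4.
$$

*Proof.* For $z=x+iy$, let $R=(H_\omega-z)^{-1}$ and
$$
\theta(\omega,z)=\frac{\|\Pi_\omega R\delta_0\|^2}{\|R\delta_0\|^2}.
$$
Then $\theta(\omega,z_j)=\mathbb Q(\mathcal A\mid\omega,x_0,\dots,x_j)$. By martingale convergence,
$$
e_j:=\|\theta(\omega,z_j)-1_{\mathcal A}\|_{L^2(\mathbb Q)}\to0.
$$

Let $\nu_k$ be the average over $j<k$ of the laws of $(G_0^{z_j},t_j)$ under $\mathbb Q(\cdot\mid\mathcal A)$. Every limit point of $\nu_k$ belongs to $\mathcal P$. Property 1 holds by independence. Property 2 follows on replacing $1_{\mathcal A}$ by $\theta(\omega,z_j)$, at a cost $O(e_j)$. Property 3 follows from $(G_0^{z_j})^{t_j+i}=G_0^{E+iy_j}$ and the averaging over $j$.

Put $O_j=\operatorname{osc}((H_\omega-x_j)/y_j)$. For this rescaled Jacobi matrix,
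$$
g_n=G_n^{z_j},\qquad K(n)=\frac{|G(n,0;z_j)|^2}{\|R\delta_0\|^2}.
$$
Since $O_j\ge\Psi(G_0^{z_j})$, Lemma 5.1 and (5.2) give
$$
\liminf_{k\to\infty}\frac1k\sum_{j<k}\mathbb E[O_j\mid\mathcal A]\ge c_0(\varepsilon).
$$
It therefore suffices to prove that
$$
\mathbb E[1_{\mathcal A}O_j]\le4\,\mathbb E[1_{\mathcal A}D_j]+4e_j+2\|a\|_\infty2^j4^{-k}. \tag{5.3}
$$

Let $T$ act on pairs by $(\omega,U)\mapsto(T\omega,U+1\bmod L)$. Fix $j$. Let $D^{(n)}$ and $\theta^{(n)}$ denote $D_j$ and $\theta$ evaluated at $T^n(\omega,U)$, with the same $z=z_j$. The reference measure is unchanged by $T^n$ for $n\in I$, where we take $I=\mathbb Z$ if $\rho=N$. By the triangle inequality,
$$
O_j\le2D^{(0)}+2\sum_nK(n)D^{(n)}+\sum_{n\notin I}K(n). \tag{5.4}
$$

We first bound the last term. Let $X$ be the position operator. Then $XR\delta_0=-R[X,H_\omega]R\delta_0$, so
$$
\sum_n n^2K(n)\le(2\|a\|_\infty/y_j)^2.
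$$
A given $n$ lies outside $I$ with probability at most $|n|/L$. The last term of (5.4) thus has mean at most $2\|a\|_\infty2^j4^{-k}$.

For the middle term, choose $n$ with distribution $K$. The law of $(\omega,U,x_j,n)$ has density $\pi^{-1}y_j|G(n,0;z_j)|^2$. Since $G$ is symmetric and covariant, this law is invariant under
$$
((\omega,U),x,n)\mapsto(T^n(\omega,U),x,-n).
$$
Therefore
$$
\begin{aligned}
\mathbb E\Bigl[1_{\mathcal A}\sum_nK(n)D^{(n)}\Bigr]&=\mathbb E\sum_nK(n)\theta^{(0)}D^{(n)}=\mathbb E\sum_nK(n)\theta^{(n)}D^{(0)}\\
&\le\mathbb E[1_{\mathcal A}D_j]+\mathbb E\sum_nK(n)|\theta^{(n)}-\theta^{(0)}|.
\end{aligned}\tag{5.5}
$$

To bound the error in (5.5), fix $z$ and let $\Theta$ be multiplication by the sequence $\theta^{(n)}$. For a covariant family of operators $A_\omega$, the norm
$$
\|A\|_2=\Bigl(\int\|A_\omega\delta_0\|^2d\mathbf P\Bigr)^{1/2}
$$
is unchanged by taking adjoints. Since $R$ is normal and commutes with $\Pi$,
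$$
\|\Theta R-R\Theta\|_2=\|(\Theta-\Pi)R-R(\Theta-\Pi)\|_2\le2\|R(\Theta-\Pi)\|_2 .
$$
By the spectral theorem,
$$
\|R(\Theta-\Pi)\delta_0\|^2=\int\frac{(\theta^{(0)}-1_{\mathcal A_\omega}(E))^2}{|E-z|^2}\,d\mu(E).
$$
Square the preceding inequality, multiply by $y_j/\pi$, and integrate in $x$. This gives
$$
\mathbb E\sum_nK(n)(\theta^{(n)}-\theta^{(0)})^2\le4e_j^2.
$$
So the error in (5.5) is at most $2e_j$, and (5.3) follows. ∎

### 5.4. Conclusion of the Proof

*Proof of Theorem 2.2.* Let $\gamma(\omega,E)$ be the left-hand side of (2.2), with $w_n(E)$ in place of $u_E(n)^2$. By (3.1) and (3.2), this replacement changes nothing at almost every point where $\varphi(\Lambda_\omega,E)>0$. Let $\Delta(\omega,E)$ be the left-hand side of (2.3).

The measures $\Lambda_\omega$ and $\Lambda_{T\omega}$ are equivalent. By Lemma 3.1, the following three sets are invariant:
$$
\begin{aligned}
\mathcal A_1&=\{\varphi(\Lambda_\omega,E)\ge\varepsilon,\ \gamma\ge1-c\},\\
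\mathcal A_2&=\{\varphi(\Lambda_\omega,E)\ge\varepsilon,\ \Delta\le c\},\\
\mathcal A_3&=\{\varphi(N,E)\ge\varepsilon,\ \Delta\le c\}.
\end{aligned}
$$
We show that they are $\mathbb Q$-null if $c$ is small in terms of $\varepsilon$. By invariance, their sections are then almost surely null for both $\mu_{\omega,0}$ and $\mu_{\omega,1}$, which proves the theorem.

Suppose that one of them, call it $\mathcal A$, has positive probability. We first prove that
$$
\limsup_{k\to\infty}\frac1k\sum_{j<k}\mathbb E[D_j\mid\mathcal A]\le c. \tag{5.6}
$$

For $\mathcal A_1$, use the reference measure (5.1). Then
$$
Z_\infty=\frac{Lw_0}{\sum_{n\in I}w_n}.
$$
With probability tending to one, $I$ contains $[-L/k,L/k]\cap\mathbb Z$. Hence, on $\mathcal A_1$, we have $\log Z_\infty\le(c\log4+o(1))k$ in probability.

For $\mathcal A_2$ and $\mathcal A_3$, use $\rho=N$. Let $c'>c$. At a point with $\Delta\le c$, there is a constant $C$ such that
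$$
\mu(B(E,r))\le C\max\{1,r^{-c'}\}\,N(B(E,r))\quad\text{for all }r>0.
$$
For any finite measure $\mu'$, the quantity $y\operatorname{Im}F_{\mu'}(E+iy)$ is comparable to $\sum_{l\ge0}4^{-l}\mu'(B(E,2^ly))$. Together with Harnack's inequality, this gives
$$
Z_k\le C'(1+t_k^2)^2\,2^{c'k}.
$$
Thus, on $\mathcal A$, we have $\log Z_k\le(c\log2+o(1))k$ in probability.

In all three cases, (5.6) now follows from Lemma 5.2, because $0\le D_j\le1$ and $\frac12\log4<1$.

Next we verify (5.2) with $\varepsilon/2$ in place of $\varepsilon$. For $\mathcal A_1$ and $\mathcal A_2$, this follows from Lemma 3.1 and Fatou's lemma.

For $\mathcal A_3$, choose $A$ with $\mathbb Q(|t_j|>A)\le\varepsilon/8$. By uniform continuity on $\mathcal H\times[-A,A]$, there is $C_\varepsilon$ such that for all $g,f\in\mathcal H$ and $t\in\mathbb R$,
$$
|d(g^{t+i},\mathcal T)-d(f^{t+i},\mathcal T)|\le\frac\varepsilon4+C_\varepsilon\,d(g,f)^2+1_{\{|t|>A\}}.
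$$
Apply this with $g=G_0^{z_j}$, $f=F_N^{z_j}$ and $t=t_j$. Fatou's lemma and (5.6) give (5.2) with $\varepsilon/2$, provided that $C_\varepsilon c\le\varepsilon/8$.

Lemma 5.3 and (5.6) now yield $c\ge c_0(\varepsilon/2)/4$. This is a contradiction for
$$
c=\min\Bigl\{\frac{c_0(\varepsilon/2)}5,\ \frac{\varepsilon}{8C_\varepsilon}\Bigr\},
$$
a number that depends only on $\varepsilon$. ∎

## 6. Proof of the Corollaries

*Proof of Corollary 2.4.* (a) Let $f_j=F_{\Lambda_\omega}^{E+i2^{-j}}$. By porosity, $\sigma_{f_j}$ vanishes on an open subinterval of $[0,1]$ of length $\beta$. The functions with this property form a compact subset of $\mathcal H$ that does not contain the constant $i$. So $d(f_j,i)\ge\varepsilon_1(\beta)>0$ for all $j$.

Now consider the continuous function
$$
\ell(g)=-\log_2\bigl(\tfrac12\operatorname{Im}g(i/2)\bigr).
$$
It takes values in $[0,2]$ and vanishes at $g=-1/w$. With $M(y)=y\operatorname{Im}F_{\Lambda_\omega}(E+iy)$, we have
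$$
\ell(f_j)=\log_2\frac{M(2^{-j})}{M(2^{-j-1})}.
$$

If the lower local dimension at $E$ is at least $\alpha$, then $M(y)=O(y^{\alpha'})$ for every $\alpha'<\alpha$. Hence the averages of $\ell(f_j)$ have lower limit at least $\alpha$. It follows that $\ell(f_j)\ge\alpha/2$ on a set of $j$ of lower density at least $\alpha/4$. For these $j$ we have $d(f_j,-1/w)\ge\varepsilon_2(\alpha)>0$. Therefore
$$
\varphi(\Lambda_\omega,E)\ge\frac\alpha4\min\{\varepsilon_1,\varepsilon_2\},
$$
and Theorem 2.2 applies.

(b) Apply (a) with $\alpha=\frac12\dim_PN$. The upper local dimension of $N$ is at most $\dim_PN$ outside an $N$-null set, and this set is almost surely $\Lambda_\omega$-null. At $\Lambda_\omega$-almost every $E$, the lower local dimension of $\Lambda_\omega$ is therefore either less than $\alpha$ or, by (2.3), at most $\dim_PN-c$. Take $\delta=\min\{\alpha,c\}$. ∎

*Proof of Corollary 2.5.* We use three known facts, each valid for every $\lambda>0$.

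1. The spectrum is a dynamically defined Cantor set [DGY16]. It is therefore porous, by the bounded distortion property of such sets [PT93, Chapter 4].
2. The measure $N$ is exact dimensional [DGY16], so $\dim_PN=\dim_HN$.
3. There is $\alpha>0$ such that all spectral measures, for all phases, give zero weight to sets of zero $\alpha$-dimensional Hausdorff measure [DKL00].

By the third fact, $\Lambda_\omega$ has lower local dimension at least $\alpha$ almost everywhere. Averaging over $\omega$ also gives $\dim_HN\ge\alpha$. Both assertions now follow from Corollary 2.4. ∎

*Proof of Corollary 2.6.* Fix $(\omega,E)$ satisfying (2.3), and choose radii $r_l\le2^{-l}$ along which the upper limit is attained. The mean of $\Lambda_{\omega'}$ is $2N$. By Markov's inequality and the Borel–Cantelli lemma, for almost every $\omega'$ and all large $l$,
$$
\Lambda_{\omega'}(B(E,r_l))\le l^2N(B(E,r_l)).
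$$
Since $\log l=o(\log(1/r_l))$, the upper limit does not decrease when $N$ is replaced by $\Lambda_{\omega'}$. Fubini's theorem completes the proof. ∎
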